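\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\de}{\partial}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title[Bisectional curvature on singular varieties]{Nonnegative bisectional curvature on singular varieties and bases of Lagrangian fibrations}
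\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the normal projective varieties that carry a K\"ahler current with bounded potentials which is smooth, with nonnegative bisectional curvature, on a Zariski open set. They have quotient singularities, and their orbifold universal cover splits isometrically into a Euclidean space, weighted projective spaces and compact Hermitian symmetric spaces. This extends the parallel splitting theorem of Li--Tosatti to singular bases and to metrics that are not special K\"ahler.
\end{abstract}
\maketitle

\section{Introduction}

Let $X^{2n}$ be a compact hyperk\"ahler manifold and $f:X\to B$ a holomorphic Lagrangian fibration onto a normal space. Following Matsushita's work \cite{Ma}, it was conjectured that $B\cong\PP^n$. For $B$ smooth this is a theorem of Hwang \cite{Hw}, extended to nonprojective $X$ by Greb--Lehn \cite{GL}. The case $n=2$ was settled in \cite{Ou,BK,HX}, and a proof in general was given in 2026 by OpenAI \cite{OAI}; see also \cite{Kim,Liu}.

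Li and Tosatti \cite{LT} approached the problem through the special K\"ahler metric $\omega_{\rm SK}$, which lives on the complement of the discriminant. Their main theorem concerns a smooth base $B$ and a family $\mu:\mathcal{U}\to B$ of minimal rational curves. It says that the summands of positive degree along the curves form a parallel subbundle $\cV\subset\mu^*TB$. Their proof uses the cubic form of special geometry and the dichotomy between isotriviality and maximal variation, and in \cite[\S8]{LT} they explain why it does not extend to singular $B$.

We show that neither the smoothness of $B$, nor the special geometry, nor the fibration is needed. Only the following three properties of $\omega_{\rm SK}$ matter.

\begin{defn}
Let $B$ be a normal projective variety, and $\omega_B$ the restriction of a Fubini--Study metric. A smooth K\"ahler metric $\omega$ on a dense Zariski open set $B^\circ=B\setminus D\subset B_{\rm reg}$ is \emph{admissible} if
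\begin{itemize}
\item[(A1)] its bisectional curvature is nonnegative;
\item[(A2)] $\omega\geq C^{-1}\omega_B$ for some $C>0$;
\item[(A3)] each point of $B$ has a neighborhood $U$ such that $\omega=\ddbar\vp$ on $U\cap B^\circ$ with $\vp$ bounded.
\end{itemize}
\end{defn}

No assumption is made on the singularities of $B$. Our main result is:

\begin{theorem}\label{main}
Let $B$ be a normal projective variety with an admissible metric $\omega$.
\begin{itemize}
\item[(a)] $B$ has only quotient singularities, so it underlies a unique orbifold $\cB$ whose isotropy groups contain no reflections.
\item[(b)] The universal cover of $\cB$ is biholomorphic to
$$\C^k\times P_1\times\dots\times P_a\times M_1\times\dots\times M_b,$$
where the $P_i$ are weighted projective spaces and the $M_j$ are irreducible compact Hermitian symmetric spaces of rank at least $2$. The pullback of $\omega$ is the product of a Euclidean metric, of admissible metrics on the $P_i$, and of smooth symmetric metrics on the $M_j$.
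\end{itemize}
\end{theorem}

Every factor in this list occurs, and neither (A2) nor (A3) can be omitted (Section \ref{se8}). The theorem of Li--Tosatti now takes the following form.

\begin{corollary}\label{split}
In Theorem \ref{main}, suppose that $b=0$. This always holds if $\omega$ is special K\"ahler. Let $\mu:\mathcal{U}\to\cB$ be any connected family of rational curves $\PP^1\to\cB$. Then $\mu^*T\cB$ is nef on each curve, and its summands of positive degree form a subbundle $\cV$ which is preserved, over $B^\circ$, by the pullback of the Chern connection.
\end{corollary}

For the base of a Lagrangian fibration, Theorem \ref{main} gives a weighted projective space. When $X$ is projective, a short Riemann--Roch computation then recovers the theorem $B\cong\PP^n$ of \cite{OAI} (Section \ref{se7}).

When $B$ and $\omega$ are both smooth, Theorem \ref{main} is Mok's solution of the generalized Frankel conjecture \cite{Mok}. He--Sun \cite{HS} proved its Sasakian analog for smooth metrics, and Li--Zhou \cite{LZ} characterized finite quotients of weighted projective spaces by the ampleness of the orbifold tangent bundle. For klt varieties with positively curved tangent sheaf, Iwai--Matsumura--Zhong \cite{IMZ} obtained a rationally connected fibration over an abelian variety after a quasi-\'etale cover. For bases of Lagrangian fibrations part (a) is of course contained in \cite{OAI}; see also \cite{Liu2} on finite images of smooth varieties.

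Here is the idea of the proof. By (A1) and (A2), the length of a holomorphic $1$-form along a curve obeys the maximum principle, even where the curve crosses $D$. By duality, this gives a lower bound for the space of deformations of a holomorphic disc. Condition (A3) gives an upper bound for the deformations that fix a point. In Section \ref{se3} we show that the two bounds match, and that a slice of the space of discs is then an orbifold chart. In Section \ref{se4} we prove that $T\cB$ is nef on every rational curve, including those inside $D$. This lets us run Mori's argument \cite{Mor}, in the orbifold form of \cite{CT,LZ}. If it does not produce a weighted projective space, then the minimal curves lift to $T^*\cB$ and sweep out a nontrivial cone. In Section \ref{se5} we show that this cone is parallel, and conclude with Berger's theorem, as Mok does. The proof is completed in Section \ref{se6}.

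\section{Estimates on admissible metrics}\label{se2}
\subsection{Notation}
We write $n=\dim B$, $g$ for the metric, $h$ for the dual metric, and $\nabla$ for the Chern connection. Orbifolds are connected and effective, and maps between them are morphisms of stacks. For the sake of induction we allow reflections from Section \ref{se4} on. An orbifold is \emph{projective} if its underlying space is. A metric on it is admissible if (A1)--(A3) hold in the charts, with $\omega_B$ Euclidean. We enlarge $D$ whenever convenient; in particular it contains the orbifold locus.

By (A1), the function $\log|\xi|_g$ is plurisubharmonic (psh) on $T^*B^\circ$, and $\log\det h$ is psh in local coordinates. By (A2), both extend across $D$ as psh functions in any smooth chart. The potentials in (A3) extend to bounded psh functions on the normal space $B$ \cite{GR}. In particular $g$ has locally integrable coefficients in any smooth chart.

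Suppose that $U\to U/\Gamma\subset B$ is a chart without reflections. Then $\log|\xi|_g$ extends across the preimage of $B_{\rm sing}$, which has codimension at least $2$, so it is locally bounded above on $T^*U$. Thus (A2) holds in $U$.

\begin{lemma}\label{ext}
On an orbifold with an admissible metric, an orthogonal parallel splitting $TB^\circ=T_1\oplus T_2$ extends to a splitting of $T\cB$ into integrable holomorphic subbundles. In product charts $U_1\times U_2$ the metric is a sum $\omega_1+\omega_2$ of admissible metrics on the factors.
\end{lemma}
\begin{proof}
The projection onto $T_1$ is parallel, hence holomorphic. It sends a holomorphic $1$-form on a chart to a form of bounded $g$-length. This form is $L^2$ for the Euclidean metric because $\mathrm{tr}\,g$ is integrable, so it extends across $D$. Thus the projection extends as an idempotent, and has constant rank. Integrability and the splitting of $\omega$ hold off $D$ by de Rham's theorem. Restriction to general slices shows that $\omega_1,\omega_2$ are admissible.
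\end{proof}

\begin{lemma}\label{reg}
If $\ddbar\log\det h=\lambda\omega$ as currents on a smooth chart, with $\lambda\in\mathbb{R}$, then $\omega$ is a smooth K\"ahler metric on the whole chart.
\end{lemma}
\begin{proof}
The function $\log\det h-\lambda\vp$ is pluriharmonic. As $\vp$ and $h$ are bounded, $g$ is locally bounded above and below. So $\vp$ has bounded Laplacian and solves a Monge--Amp\`ere equation with positive H\"older right-hand side. It is $C^{2,\alpha}$ by \cite{Wa}, and smooth by Schauder theory.
\end{proof}

\subsection{Behavior near a divisor}
\begin{lemma}\label{div}
Let $\omega$ be admissible on a polydisc, with $D=\{z_1=0\}$. There is $\beta\in(0,1]$ with the following properties.
\begin{itemize}
\item[(a)] The function $u=\log\det h-2(1-\beta)\log|z_1|$ is psh, with zero generic Lelong number along $D$.
\item[(b)] In the multivalued coframe
\begin{equation}\label{frame}
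e^1=z_1^{\beta-1}dz_1,\qquad e^j=dz_j\quad(j\geq2),
\end{equation}
each coefficient of a parallel holomorphic tensor on $\{z_1\neq0\}$ is $z_1^\gamma$ times a holomorphic function on the polydisc, for some $\gamma\geq0$ in $\mathbb{Z}+\beta\mathbb{Z}$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\log|dz_1|_g=(1-\beta)\log|z_1|+\psi$, where $\beta\leq1$ and $\psi$ is psh with zero generic Lelong number along $D$. Since $g_{1\ov1}\geq|dz_1|_g^{-2}\geq C^{-1}|z_1|^{2\beta-2}$ is integrable, $\beta>0$. The matrix of $h$ in the coframe \eqref{frame} is locally bounded and has determinant $e^u$, so $u$ is psh. Cramer's rule gives $e^u=e^{2\psi}/\det g'$, where $g'=(g_{j\ov k})_{j,k\geq2}$. This proves (a) if $n=1$.

If $n\geq 2$ and (a) fails, then $\mathrm{tr}\,g'\geq C^{-1}e^{a\psi}|z_1|^{-b}$ for some $a,b>0$. For every $m$ the psh function $\vp(t^m,z_2,\dots,z_n)$ has Laplacian of locally finite mass, so $|z_1|^{2/m-2}\,\mathrm{tr}\,g'$ is locally integrable. Taking $m$ large, $e^{a\psi}|z_1|^{-2-\ve}$ is locally integrable for some $\ve>0$. By Skoda's theorem, every power of $e^{-\psi}$ is integrable near a very general point of $D$. H\"older's inequality then makes $|z_1|^{-2}$ integrable there, which is false.

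A parallel tensor has constant length, so its coefficients in \eqref{frame} are $O(e^{-ku})$ for some $k$. By (a) and Skoda's theorem they are in $L^p$ near a very general point of $D$, for every $p$. Each is an integral power of $z_1^\beta$ times a Laurent series in $z_1$, so no negative exponent can occur.
\end{proof}

\section{Holomorphic discs and quotient singularities}\label{se3}
In this section we prove Theorem \ref{main}(a). We may assume $n\geq2$. Fix $x\in B$ and an affine neighborhood $Y\subset\C^N$ with $x=0$. Choose a finite map $\pi:Y\to\C^n$ and a polynomial $\delta\neq0$ such that $\pi$ is unramified over $\{\delta\neq0\}$ and the preimage of this set lies in $B^\circ$. We write $\delta$ also for $\delta\circ\pi$, and take $D\cap Y=\{\delta=0\}$. Using $d\pi$, vector fields and $1$-forms along a curve not contained in $D$ become $n$-tuples of functions.

\subsection{Two preliminary facts}
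\begin{lemma}\label{codim}
There is a Zariski open set $Y'\supset Y_{\rm reg}$ with quotient singularities whose complement in $Y$ has codimension at least $3$.
\end{lemma}
\begin{proof}
Take a resolution $\hat B\to B$ which is an isomorphism over $B_{\rm reg}$, with exceptional locus a divisor $\sum E_i$. In coordinates on $\hat B$, the function $\log\det h$ is psh off the $E_i$, and by (A2) it grows at most logarithmically along them. So $c_1(\hat B)$ contains a current $\Theta+\sum b_i[E_i]$, where $\Theta\geq0$ has zero generic Lelong number along each $E_i$. The volume of $\omega$ is finite by (A3), so $b_i<1$.

Let $\hat S\to S$ be the induced resolution of a very general complete intersection surface in $B$. The current $\Theta$ has zero generic Lelong number along each exceptional curve of $\hat S$, so it has nonnegative degree on it. Thus $-(K_{\hat S}+\sum b_iE_i|_{\hat S})$ is nef over $S$. By the negativity lemma the numerical discrepancies are at least $-b_i>-1$. Hence $B$ is klt in codimension $2$ \cite[\S4.1]{KM}, and klt varieties have quotient singularities in codimension $2$ \cite[Proposition 9.3]{GKKP}.
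\end{proof}

\begin{lemma}\label{length}
There is a path in $Y\setminus D$ of finite $g$-length which converges to $x$.
\end{lemma}
\begin{proof}
We follow the proof of strong openness in \cite{GZ,Ph}. Take a holomorphic arc $\alpha(t)$ with $\alpha(0)=x$ and $\alpha(t)\notin D$ for $t\neq0$. Let $J_\ve$ be the module of germs of holomorphic vector fields $v$ along the punctured arc with $\int|v|_g^2|t|^{-\ve}<\infty$. By (A2) we have $J_0\subset\cO^n$, so $J_0$ is free. By (A3) we have $\alpha'\in J_0$. It suffices to prove that $J_0=\bigcup_{\ve>0}J_\ve$, since then almost every radius has finite length by Cauchy--Schwarz.

Otherwise, Nakayama's lemma gives an $\cO$-linear map $\eta:J_0\to\cO$ and $v\in J_0$ such that $\eta(v)=1$ and $\eta(J_\ve)\subset t\cO$ for all $\ve>0$. We view $\eta$ as a meromorphic $1$-form along $\alpha$, on a small disc $|t|<r$. Choose $t_i\to0$ with $|t_i||v(t_i)|_g\to0$, and put $\ve_i=1/|\log|t_i||$. On the punctured disc the metric $|t|^{-\ve_i}g$ is Nakano semipositive. The extension theorem \cite{Oh} gives $v_i$ with $v_i(t_i)=v(t_i)$ and $\int|v_i|^2_g|t|^{-\ve_i}\leq C|v(t_i)|^2_g$. The holomorphic function $\eta(v_i)$ vanishes at $0$ and is at most $C|v(t_i)|_g$ on $|t|=r/2$. The Schwarz lemma gives $1\leq C|t_i||v(t_i)|_g$, a contradiction.
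\end{proof}

\subsection{Spaces of discs}
Let $A$ be the algebra of functions continuous on the closed unit disc and holomorphic inside. A \emph{disc} is a map $f\in A^N$ with values in $Y$ such that $\delta\circ f$ has no zeros on the circle. It is \emph{regular} if its image lies in $Y_{\rm reg}$. Let $\cC$ be the set of discs which are uniform limits of regular discs.

Let $q=q_f$ be the monic polynomial with the same zeros and multiplicities as $\delta\circ f$. It depends continuously on $f$, and its degree $k$ is locally constant. Put
$$\Lambda_f=\{\eta\in q^{-1}A^n:\ |\eta|_g\text{ is bounded}\},\qquad L_f=\{v\in A^n:\ \langle\Lambda_f,v\rangle\subset A\}.$$
Then $A^n\subset\Lambda_f$ and $qA^n\subset L_f$. The residue pairing $\oint\langle\eta,v\rangle dt$ between $q^{-1}A^n/A^n$ and $A^n/qA^n$ is perfect, and $L_f$ is the annihilator of $\Lambda_f$. For $\eta\in\Lambda_f$, the function $\log|\eta|_g$ is subharmonic on the whole disc.

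We first reduce to finite dimensions, much as in Drinfeld's description of arc spaces \cite{Dr}.

\begin{lemma}\label{lift}
Let $f$ be a disc close to a given disc $f_0$, and let $r\in A^n$ be small. Then $\pi f+q_fr$ lifts to a disc $f^r$ which agrees with $f$ at the zeros of $q_f$ and avoids $D$ elsewhere. Moreover $f^r\to f_0$ as $(f,r)\to(f_0,0)$.
\end{lemma}
\begin{proof}
We have $|\delta(\pi f)|\geq C^{-1}|q_f|$, uniformly in $f$. So if $q_f(t)\neq0$, the segment from $\pi f(t)$ to $\pi f(t)+q_f(t)r(t)$ avoids $\{\delta=0\}$. Lift it starting at $f(t)$, and let $f^r(t)$ be the endpoint. As $t$ tends to a zero $a$ of $q_f$, the lifted segments shrink to $f(a)$, since $\pi$ is finite. So $f^r$ is holomorphic. The convergence holds on the circle, hence everywhere.
\end{proof}

Fix $f\in\cC$ and a finite-dimensional subspace $E\subset A^n$ containing the polynomials of degree $\leq k$. For small $p\in E$, the restriction of $\pi f+p$ to the circle has a unique lift close to $f$. It extends to a disc $f_p$ precisely when its negative Fourier coefficients vanish, and this defines an analytic germ in $E$. The nonregular discs form an analytic subset of this germ. Let $W$ be the union of the components not contained in that subset. We write $L_p=L_{f_p}$, and so on.

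\begin{lemma}\label{model}
\begin{itemize}
\item[(a)] We have $0\in W$.
\item[(b)] If $p\in W$ and $f_p$ lies in $Y'$, then $f_p$ lifts locally to the orbifold charts. Let $T_p\subset A^n$ be the module of vector fields along $f_p$ that are holomorphic in these charts. Then $W$ is smooth at $p$, with tangent space $E\cap T_p$.
\item[(c)] Let $p_i\to p$ in $W$, with $f_{p_i}$ in $Y'$. Every limit of $E\cap T_{p_i}$ contains $E\cap L_p$, and every limit of $E\cap tT_{p_i}$ contains $E\cap tL_p$.
\item[(d)] Each component of the tangent cone of $W$ at $p$ contains $E\cap L_p$. The same holds for every branch of $W$ at $p$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $f_i\to f$ be regular. Division by $q_{f_i}$ gives $\pi f_i-\pi f=p_i+q_{f_i}r_i$, with $\deg p_i<k$ and $p_i,r_i\to0$. The disc $f_i^{-r_i}$ is regular and lifts $\pi f+p_i$.

(b) The charts are unramified over $Y_{\rm reg}$. So the regular discs near $f_p$ lift to charts on fixed neighborhoods of the zeros of $q_p$, and so do their limits. Once the lifts of $f_p$ are chosen, every nearby member of $W$ has unique lifts close to them. Gluing the charts along the graph of $f_p$, the lifted discs become sections of a submersion, and form a Banach manifold \cite{Fo}. The map $\pi$ immerses it in $A^n$, with tangent space $T_p$ at $f_p$. Lemma \ref{lift} shows that $T_p\supset q_pA^n$, so the immersion is transverse to $E$. Their intersection is a manifold germ which contains $W$ and agrees with $W$ near regular discs. It therefore equals $W$ near $p$.

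(c) The annihilator of $T_{p_i}$ consists of the $1$-forms that are holomorphic in the charts, so it lies in $\Lambda_{p_i}$. Write it as $A^n+q_{p_i}^{-1}R_i$, with $R_i$ a space of polynomials of degree $<k$. We may assume $R_i\to R$. Since the lengths of these forms are controlled on the circle, the maximum principle gives $q_p^{-1}R\subset\Lambda_p$. No nonzero element of $q_p^{-1}R$ annihilates $E$, so $E\cap T_{p_i}$ converges to the annihilator of $q_p^{-1}R$ in $E$. This contains $E\cap L_p$. For the second statement, use $tq$ in place of $q$.

(d) The tangent space at a general point of a component of the tangent cone is a limit of tangent spaces of the given branch \cite{LeT}. By (c), the component is invariant under translation by $E\cap L_p$, and it contains the origin.
\end{proof}

\subsection{A disc through the singular point}
Let $d\sigma$ be the normalized measure on the circle.

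\begin{lemma}\label{HB}
Let $f$ be a disc with $f(0)\notin D$, let $w$ be a positive continuous function on the circle, and let $v_0\in T_{f(0)}Y$ satisfy $|v_0|_g<\exp\int\log w\,d\sigma$. Then there is $v\in L_f$ with $v(0)=v_0$ and $|v|_g\leq w$ on the circle.
\end{lemma}
\begin{proof}
By subharmonicity and Jensen's inequality, there is $\theta<1$ such that $|\langle\eta(0),v_0\rangle|\leq\theta\int w|\eta|_g\,d\sigma$ for all $\eta\in\Lambda_f$. The Hahn--Banach theorem gives a measurable $v$ with $|v|_g\leq\theta w$ and $\int\langle\eta,v\rangle d\sigma=\langle\eta(0),v_0\rangle$. Taking $\eta\in A^n$ shows that $v$ is bounded holomorphic with $v(0)=v_0$. Taking $\eta\in t\Lambda_f$ shows that $v$ annihilates $\Lambda_f$. To make $v$ continuous, write $v=p+qr$ with $p$ a polynomial, and replace $r(t)$ by $r(\rho t)$ with $\rho$ close to $1$. The bound $|v|_g\leq w$ persists, since the constraint is convex and varies continuously on the circle.
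\end{proof}

\begin{proposition}\label{through}
There is $f\in\cC$ with $f(0)=x$.
\end{proposition}
\begin{proof}
On any complex manifold, the Poisson disc envelope of a plurisuperharmonic function is psh \cite{Ed,LS}. Thus, on $Y_{\rm reg}\cap\{|z|<1\}$, the infimum of $-\int\log|\delta\circ f|\,d\sigma$ over closed analytic discs in this manifold centered at $y$ is a psh function of $y$. Since $Y$ is normal, it is bounded above near $x$. After shrinking the discs slightly, we obtain $\kappa>0$ such that every $y\notin D$ near $x$ is the center of a regular disc $f_0$ in the unit ball with
$$\exp\int\log w\,d\sigma>\kappa,\qquad w:=|\delta\circ f_0|.$$

Put $\dist(f,f')=\max_{|t|=1}|f-f'|/w$. There is $c>0$, independent of $y$, such that $\dist(f,f_0)\leq c$ forces $|f|<2$ and $|\delta\circ f|\geq w/2$ on the circle. So $\cC_0=\{f\in\cC:\dist(f,f_0)\leq c\}$ is complete. Choose $C$ with $|\cdot|\leq C|\cdot|_g$ on $\{|z|<2\}$, and put $K=2C/\kappa$.

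Let $f\in\cC_0$, and suppose that $f(0)$ lies in a normal geodesic ball of $Y\setminus D$ centered at $y'$, at distance $\ve$ from $y'$. Assume that $\dist(f,f_0)+K\ve<c$. We claim that there is $f'\in\cC_0$ with
\begin{equation}\label{step}
f'(0)=y',\qquad\dist(f,f')\leq K\ve.
\end{equation}
Apply Ekeland's principle \cite{Ek} to $\Phi(f')=d_g(f'(0),y')$ on $\{\Phi\leq\ve\}\subset\cC_0$. It gives $f'$ such that $\dist(f,f')\leq K\ve$ and
$$\Phi(f'')\geq\Phi(f')-K^{-1}\dist(f',f'')\quad\text{for all }f''.$$
Suppose that $f'(0)\neq y'$. Let $v_0$ be the vector of length $\kappa$ at $f'(0)$ pointing towards $y'$, and take $v\in L_{f'}$ from Lemma \ref{HB}. Lemma \ref{model}(d), applied at $f'$ with $E\ni v$, gives $s_i\downarrow0$ and $f_i''\in\cC$ with $\pi f_i''=\pi f'+s_iv+o(s_i)$. These discs decrease $\Phi$ by $\kappa s_i+o(s_i)$, while $\dist(f',f_i'')\leq Cs_i+o(s_i)$. Hence $\kappa\leq C/K=\kappa/2$. This contradiction proves \eqref{step}.

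Now choose $y$ on the path of Lemma \ref{length} so that the remaining length is less than $c/K$. Subdivide the rest of the path into short arcs and apply \eqref{step} to each. The resulting sequence in $\cC_0$ is Cauchy, and its limit is centered at $x$.
\end{proof}

\subsection{The dimension count}
Define $W$ using the disc of Proposition \ref{through}.

\begin{lemma}\label{fiber}
Let $|a|<1$, and let $S\subset W$ be a complex submanifold of $E$ on which $f_p(a)$ is constant. For almost every $p\in S$, the tangent space of $S$ at $p$ lies in $E\cap(t-a)L_p$.
\end{lemma}
\begin{proof}
Let $\vp$ be a bounded psh potential near the point $f_p(a)$. The mean of $\vp(f_p(t))$ over $|t-a|=r$ is psh in $p\in S$, and decreases to a constant as $r\downarrow0$. So its Laplacian in local coordinates $p_j$ on $S$ tends weakly to zero. By Fatou's lemma, for almost every $p$,
$$\liminf_{r\to0}\int_0^{2\pi}\sum_j|\de_{p_j}f_p(a+re^{i\theta})|_g^2\,d\theta=0.$$
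For such $p$ and any $\eta\in\Lambda_p$, the meromorphic function $\langle\eta,\de_{p_j}f_p\rangle$ is therefore holomorphic and zero at $a$.

Near a general $p$, each other zero of $q_p$ is a holomorphic function $a'(p)$. Apply the same argument to $f_p(t+a'(p))$ at $t=0$. The means are uniformly bounded psh functions, so the lower limit is now finite almost everywhere. Thus $\langle\eta,\de_{p_j}f_p+(\de_{p_j}a')\de_tf_p\rangle$ has no pole at $a'$. Neither has $\langle\eta,\de_tf_p\rangle$, which is $L^2$ because $f_p$ has finite area. Hence $\langle\eta,\de_{p_j}f_p\rangle\in(t-a)A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $W_1$ be a local irreducible component of $W$, and $S$ a component of a fiber of $\ev_a:W_1\to Y$, $p\mapsto f_p(a)$. Since $E+(t-a)q_pA^n=A^n$, the space $E\cap(t-a)L_p$ has codimension $n$ in $E\cap L_p$. Lemmas \ref{fiber} and \ref{model}(c) give, for almost every $p\in S$,
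\begin{equation}\label{count}
\dim W_1-n\leq\dim S\leq\dim(E\cap L_p)-n\leq\dim W_1-n.
\end{equation}
So equality holds throughout. In particular, all fibers of all the maps $\ev_a$ have codimension $n$. By Lemma \ref{codim}, the set $\Sigma$ of discs that meet $Y\setminus Y'$ has codimension at least $2$ in $W_1$.

Now take $S$ in the fiber $\ev_0^{-1}(x)$. Choose a smooth point $s\in S$ of the reduced fiber at which Lemma \ref{fiber} applies, and replace $W_1$ by a branch at $s$ containing $S$. By \eqref{count}, the only limit of tangent spaces of $W_1$ at $s$ is $E\cap L_s$. By Lemma \ref{model}(d), this space is also the tangent cone. A linear projection $W_1\to E\cap L_s$ is therefore finite near $s$, and by Lemma \ref{model}(b) it is unramified off $\Sigma$. The complement of an analytic set of codimension $2$ in a ball is simply connected, so the projection has degree one. Thus $W_1$ is smooth at $s$.

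The tangent space of $S$ at $s$ is $E\cap tL_s$. Let $U\subset W_1$ be a general $n$-dimensional submanifold through $s$. It is transverse to $S$, so $\ev_0:(U,s)\to(Y,x)$ is finite, and it meets $\Sigma$ in codimension at least $2$. If $p\notin\Sigma$ and $f_p(0)\in Y_{\rm reg}$, the kernel of $d\,\ev_0$ at $p$ is $E\cap tT_p$. By Lemma \ref{model}(c) and equality of dimensions, this kernel tends to $E\cap tL_s$ as $p\to s$, so it is transverse to $U$. Hence $U\to Y$ is unramified in codimension one. As $U$ is smooth, this is the local universal cover over $Y_{\rm reg}$. It is therefore Galois, and $(Y,x)$ is a finite quotient of $(U,s)$.
\end{proof}

\section{Rational curves}\label{se4}
From now on $\cB$ is a projective orbifold with an admissible metric, and $B$ is its underlying variety.

\subsection{Freeness of all rational curves}
For curves not contained in $D$, the next statement is \cite[Lemma 4.1]{LT}. We need it for all curves.

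\begin{proposition}\label{nef}
For every map $\nu:\PP^1\to\cB$, the bundle $\nu^*T\cB$ is nef.
\end{proposition}
\begin{proof}
Write $\nu^*T\cB=\bigoplus\cO(a_j)$, and suppose that the least degree is $a_n=-b<0$. Gluing charts along the graph of $\nu$ gives a germ of manifold fibered over $\PP^1$, which is trivial over discs. So over $|z|<3$ and over $|z|>1/3$ there are holomorphic families of charts centered at $\nu(z)$, with coordinates $t$ and $t'$ related by $t_j'=z^{-a_j}t_j+O(|t|^2)$. Let $u(z,t)$ and $u'(z,t')$ be the $g$-lengths of the covectors $dt_n$ and $dt'_n$. Their logarithms are psh. Put
$$m(r)=\max\Big(\sup_{|z|\leq2,\,|t|\leq r}u,\ \sup_{|z|\geq1/2,\,|t'|\leq r}u'\Big).$$
On $|z|=2$ we have $|t'|\leq2^b|t|(1+C|t|)$, and $u\leq2^{-b}u'+C|t|$ because $h$ is bounded. The same holds on $|z|=1/2$ with the two charts exchanged. The maximum principle in $z$ gives
$$m(r)\leq2^{-b}\,m\big(2^br(1+Cr)\big)+Cr.$$
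Iterating, $m(r)\leq Cr\log(1/r)$. Since $\log m$ is convex in $\log r$, this improves to $m(r)\leq Cr$. In the chart at $z=0$ we get $g_{n\ov n}\geq u^{-2}\geq C^{-1}|t|^{-2}$. So the potential has a nonzero Lelong number at $t=0$, contrary to (A3).
\end{proof}

\subsection{Minimal teardrops}
A \emph{teardrop} is a nonconstant representable map $\nu:\PP(1,m)\to\cB$, where $m\geq1$. The source is the $t$-line together with a point $\infty$ of order $m$, at which $\tau=t^{-1/m}$ is a chart. Its vector bundles are sums of line bundles $\cO(k)$. The ideal of $\infty$ is $\cO(-1)$, the tangent bundle is $\cO(m+1)$, and $H^1(\cO(k))=0$ for $k\geq-m$. Since $\PP^1$ maps onto $\PP(1,m)$, Proposition \ref{nef} gives
$$\nu^*T\cB=\bigoplus\cO(k_j),\qquad k_j\geq0.$$
Let $\cV_\nu$ be the sum of the terms with $k_j>0$.

\begin{theorem}[Chen--Tseng \cite{CT}; see also \cite{LZ}]\label{exist}
If the canonical bundle of a projective orbifold is not nef, the orbifold contains a teardrop.
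\end{theorem}

We recall the argument, to make clear that reflections do no harm. The variety $B$ with its branch divisor is a klt pair, so it has a nontrivial contraction for which $-K_\cB$ is relatively ample. Map a smooth curve to $\cB$ with image a curve in a fiber, and reduce modulo a large prime. After composition with a power of Frobenius, the map deforms with a point fixed. By rigidity and \cite{AV}, it degenerates to a twisted stable map with a rational tail, and an end of the tail is a teardrop in the fiber. Such a teardrop of anticanonical degree greater than $2n+2$ deforms with two points fixed and breaks, and an end of the limit is a teardrop of lower degree. So teardrops of bounded degree exist for almost all primes, hence over $\C$.

For the rest of this section and in Section \ref{se5}, assume that $K_\cB$ is not nef. By Lemma \ref{ext}, $T\cB$ is an orthogonal sum of irreducible parallel subbundles. We pass to a finite \'etale cover on which their number is largest. Then \emph{each summand stays irreducible on all finite \'etale covers}.

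Embed $B\subset\PP^N$, and let $e$ be the least degree of a teardrop. The stack of one-pointed twisted stable maps of genus $0$ and degree $e$ is proper \cite{AV}, and all its members are teardrops. Indeed, in a reducible member, an end of the tree without the marking would be a teardrop, and would take up the whole degree. Any other end would then be contracted and unstable.

Fix a connected component, and let $\cH$ be the corresponding space of parametrized teardrops. Evaluation at $\infty$ maps $\cH$ to a component $I$ of the inertia stack. Locally, $I$ is the fixed locus in a chart of an element $\gamma$ of order $m$. Since $H^1(\nu^*T\cB(-1))=0$, the map $\ev_\infty:\cH\to I$ is smooth. Let $H$ be a connected component of a fiber, so that its members come with a lift to a fixed chart near $\infty$. Then
\begin{equation}\label{dimH}
\dim H=h^0(\nu^*T\cB(-1))=\sum\lceil k_j/m\rceil.
\end{equation}
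The translations of $t$ and the scalings $\C^*$ of $\tau$ act on $H$, with compact quotient.

\begin{lemma}\label{finite}
We have $H=\C\times H_0$, with translations acting on the first factor, where $H_0$ is the complement of the vertex in a normal affine cone $\ov{H}_0$. Evaluation at $t=0$ extends to a finite map $\big((\C\times\ov H_0)\setminus0\big)/\C^*\to B$.
\end{lemma}
\begin{proof}
Fix $\hat p\in\C^{N+1}$ over $\nu(\infty)$. Each $\nu\in H$ is represented by a unique polynomial map $\hat\nu(t)=\hat p\,t^e+\cdots$ without zeros. This gives an equivariant map with finite fibers from $H$ to the affine space of all polynomial maps with this leading term. That space is $\C\times\mathbb{A}$, where translations act on $\C$ and scalings act linearly on $\mathbb{A}$ with positive weights. The line $\C\times0$ consists of the maps $\hat p(t-a)^e$, and the group acts properly on its complement. Since $H$ has compact quotient, $H\to\C\times(\mathbb{A}\setminus0)$ is proper, hence finite.

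Let $H_0$ be the preimage of $0\times\mathbb{A}$, and $\ov H_0$ the normalization in $H_0$ of the closure of its image. On $\C\times\ov H_0$ the map $\nu\mapsto\hat\nu(0)$ is homogeneous of positive weight and vanishes only at the vertex. It is therefore finite.
\end{proof}

The image of $d\,\ev_0$ at $\nu\in H$ is the fiber of $\cV_\nu$ at $0$. So Lemma \ref{finite} gives
\begin{equation}\label{rk}
\dim H=1+\mathrm{rk}\,\cV_\nu\quad\text{for general }\nu\in H.
\end{equation}
By \eqref{dimH}, exactly one $k_j$ exceeds $m$ for such $\nu$. Hence $d\nu:\cO(m+1)\to\nu^*T\cB$ takes values in a single irreducible parallel summand. Call it $T_1$, let $r$ be its rank, and put $T_2=T_1^\perp$. By continuity, all members of $\cH$ are tangent to $T_1$. The normal bundle $T_2$ is flat along the leaves of $T_1$, so $\nu^*T_2$ is trivial. The family is proper and its members are free, so they pass through every point of $\cB$.

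A leaf of $T_1$ is a possibly noneffective orbifold. Its universal cover is effective, because there $T_2$ is trivial, so that the isotropy groups act faithfully on $T_1$.

\subsection{The ample case}
\begin{proposition}\label{ample}
If $\nu^*T_1$ is ample for all $\nu\in\cH$, then the universal cover of every leaf of $T_1$ is a weighted projective space.
\end{proposition}
\begin{proof}
Each leaf contains all members of some $H$. If $r=1$, a teardrop lifts to the universal cover of the leaf, which is thus compact. It is a weighted projective line by \cite{BN}.

Let $r\geq2$. By \eqref{rk}, $\dim H_0=r$. Diagonalize $\gamma$ in a chart of the leaf at $\nu(\infty)$. The coordinates of $\nu\in H$ then have the form $c_j\tau^{l_j}+O(\tau^{l_j+m})$, with $1\leq l_j\leq m$. The map $c=(c_1,\dots,c_r)$ is invariant under translations and has weights $l_j$. Its differential is the restriction of $H^0(\nu^*T_1(-1))$ modulo $\nu^*T_1(-1-m)$. This is onto, since ampleness gives $H^1(\nu^*T_1(-1-m))=0$.

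Thus $c:H_0\to\C^r$ is \'etale. It misses $0$, since the fiber over $0$ would contain an orbit. So $c:\ov H_0\to\C^r$ is finite and unramified off the origin, hence an isomorphism.

Lemma \ref{finite} now gives a map $\PP(l_1,\dots,l_r,m)\to B$. Away from one point it lifts to $\cB$ and is \'etale onto the leaf. As $r\geq2$, both properties extend over that point by purity. The weights are coprime, since $\gamma$ acts on $T_1$ with order $m$. So this is a covering of the leaf by a simply connected orbifold.
\end{proof}

\section{Constructing a parallel cone}\label{se5}
In this section we assume that $\nu^*T_1$ fails to be ample for some $\nu\in\cH$.

\subsection{The rigidity theorem}
Let $\Omega$ be the holomorphic symplectic form of $T^*\cB$. A subvariety $Z$ is \emph{coisotropic} if $TZ^\perp\subset TZ$ at its smooth points, and $TZ^\perp$ is then its \emph{characteristic foliation}. On manifolds, the link between this foliation and minimal rational curves goes back to Hwang--Ramanan \cite{HR}; see also \cite{AmV}.

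\begin{proposition}\label{cone}
There is an irreducible coisotropic cone $Z=Z_1\oplus T_2^*\subset T^*\cB$ which dominates $\cB$, such that the general fiber of $Z_1\subset T_1^*$ is neither zero nor the whole space. The characteristic leaf through a general point of $Z$ lies in a compact subvariety of $T^*\cB$.
\end{proposition}
\begin{proof}
We first find an irreducible subvariety $\cH'\subset\cH$, invariant under reparametrization, on which $\nu^*T_1$ is not ample, and such that
\begin{equation}\label{fam}
\cH'\text{ dominates }I,\qquad\dim\cH'=\dim I+1+\mathrm{rk}\,\cV_\nu\ \text{ for general }\nu\in\cH'.
\end{equation}
If $\nu^*T_1$ is not ample for general $\nu\in\cH$, take $\cH'=\cH$ and use \eqref{rk}. Otherwise $\dim H=r+1$, and ampleness fails exactly where the map $d\,\ev_0:T(H/\C^*)\to T_1$ between rank $r$ bundles degenerates. This is a hypersurface in $\cH$; let $\cH'$ be a component. By Lemma \ref{finite} it contains no $H$, so it dominates $I$ with fibers of dimension $r$. On these fibers $\ev_0$ has generic rank $r-1$. So $\mathrm{rk}\,\cV_\nu=r-1$, and \eqref{fam} holds.

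Let $\cE$ be the space of pairs $(\nu,u)$, where $\nu\in\cH'$ is general and $u\in H^0(\nu^*T^*\cB)$. These are teardrops in $T^*\cB$, and $\dim\cE=\dim I+n+1$. Let $Z$ be the closure of $\ev_0(\cE)$. The sections $u$ span the annihilator of $\cV_\nu$, so $Z=Z_1\oplus T_2^*$ with $Z_1$ not contained in the zero section.

By \eqref{fam} and Lemma \ref{finite}, the members of $\cH'$ over a general point of $I$ sweep out a variety whose general tangent space is the fiber of $\cV_\nu$. Its conormal variety is Lagrangian and lies in $Z$. These Lagrangians cover a dense subset of $Z$, so $Z$ is coisotropic. Also $TI$ surjects onto the fiber at $\infty$ of the trivial bundle $\nu^*T\cB/\cV_\nu$. So $\ev_0:\cH'\to\cB$ is dominant, and $Z$ dominates $\cB$.

Let $s$ be the codimension of $Z$. The pairing under $\Omega$ of two deformations of $(\nu,u)$ is a holomorphic function on $\PP(1,m)$, hence constant. So $\ev_\infty^*\Omega=\ev_0^*\Omega$ on $\cE$, and this form has generic rank $2(n-s)$. The map $\ev_\infty$ takes values in the symplectic space $T^*I$. If its image has dimension $z$, the rank is at least $2z-2\dim I$. Hence $z\leq n-s+\dim I$, and the general fiber $\cE'$ of $\ev_\infty$ has dimension at least $s+1$.

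This fiber is tangent to the kernel of $\ev_0^*\Omega$, so $\ev_0$ maps it locally into a characteristic leaf, which has dimension $s$. Since $u$ is determined by $u(\infty)$, Lemma \ref{finite} shows that $\ev_0|_{\cE'}$ has one-dimensional fibers. Therefore $\ev_0(\cE')$ contains an open piece of the leaf. It also contains curves, so $s\geq1$.

Finally, $H^0(\nu^*T^*\cB(-1))=0$ for every $\nu\in\cH$, and $\cH$ is compact modulo reparametrization. So $u$ is uniformly bounded in terms of $u(\infty)$, for any smooth metric on $\cB$. The closure of the constructible set $\ev_0(\cE')$ is thus a compact subvariety, and it contains the leaf.
\end{proof}

\begin{theorem}\label{rigid}
After shrinking $B^\circ$, the cone $Z$ is invariant under parallel transport over $B^\circ$.
\end{theorem}
\begin{proof}
The psh function $|\xi|_g^2$ is constant on connected compact subvarieties, hence on general characteristic leaves. Along a holomorphic curve $\xi(t)$ in such a leaf, (A1) gives
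$$0=\de_t\de_{\ov t}|\xi|_g^2\geq|\nabla_t\xi|_g^2.$$
So $TZ^\perp$ lies in the horizontal distribution $\mathrm{Hor}$ of $\nabla$. This distribution is spanned by the vectors $\de_{z_l}+\Gamma_{li}^j\xi_j\de_{\xi_i}$, and it is Lagrangian because $\Gamma_{li}^j=\Gamma_{il}^j$. Hence $\mathrm{Hor}=\mathrm{Hor}^\perp\subset TZ$ at general points of $Z$.

For large $d$, the forms of degree $d$ vanishing on $Z$ make up a subbundle of $\mathrm{Sym}^dTB^\circ$ which cuts out $Z$, after shrinking $B^\circ$. We have just shown that $\nabla$ preserves this subbundle.
\end{proof}

\subsection{Monodromy around $D$}
Let $C\subset T_1^*$ be any parallel family of algebraic cones over $B^\circ$, let $C_0$ be one fiber, and let $G$ be the group of linear automorphisms of $C_0$. Consider the frames that identify a fiber of $C$ with $C_0$, modulo the identity component $G^0$. They form a finite covering $B_C\to B^\circ$.

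In a product chart $U_1\times U_2$, both $C$ and $B_C$ are pulled back from the complement of an analytic subset of $U_1$. We work in $U_1$, near a general point of a divisor $\{z_1=0\}$ in this subset, and take $\beta$ from Lemma \ref{div}. The next lemma plays the role that the theorem of Hwang and Bakker--Schnell \cite{Hw,BS} plays in \cite{LT}.

\begin{lemma}\label{mono}
If $\beta=1$, then $B_C$ is unramified along the divisor. If $\beta<1$ and $C=Z_1$, then $B_C$ is again unramified, and the Lie algebra of $G$ contains an element of rank one.
\end{lemma}
\begin{proof}
For large $d$, let $\Pi$ be the orthogonal projection of $\mathrm{Sym}^dT_1$ onto the forms vanishing on $C$. It is a parallel holomorphic tensor, so its matrices in all frames lie in one $GL(r,\C)$-orbit. An orthogonal projection has minimal norm in its conjugacy class, so this orbit is closed \cite{KN}.

By Lemma \ref{div}(b), the matrix of $\Pi$ in the coframe \eqref{frame} has a limit as $z_1\to0$. The limit lies in the same orbit, so it defines a cone $C_\infty\cong C_0$. Only coefficients with exponent $0$ survive, so the limit is fixed by the monodromy $\rho=\mathrm{diag}(e^{2\pi i\beta},1,\dots,1)$ of the coframe. Using a local section of the orbit map near the limit, we see that the monodromy of $B_C$ is the class of $\rho^{\pm1}$ in $\pi_0(\mathrm{Aut}\,C_\infty)$. This settles the case $\beta=1$.

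Let $\beta<1$ and $C=Z_1$. It suffices to show that $C_\infty$ is invariant under all the maps $\mathrm{diag}(\lambda,1,\dots,1)$. For irrational $\beta$, the powers of $\rho$ are Zariski dense in this group.

For $\beta=a/b$, put $z_1=t^b$ and write covectors as $\xi=\eta_1t^{a-1}dt+\sum_{j\geq2}\eta_jdz_j$. In this coframe $\Pi$ is holomorphic across $t=0$, so $Z_1$ extends to a locally trivial family of cones $\hat Z$. Let $F$ be a local section of the image of $\Pi$, viewed as a function vanishing on $\hat Z$. Its Hamiltonian vector field, multiplied by $t^{a-1}$, is
$$F_{\eta_1}\de_t-F_t\de_{\eta_1}+t^{a-1}\sum_{j\geq2}\big(F_{\eta_j}\de_{z_j}-F_{z_j}\de_{\eta_j}\big).$$
This field is holomorphic, tangent to $\hat Z$, and characteristic for $t\neq0$. Suppose that $\eta_1F_{\eta_1}\neq0$ at a point of $C_\infty$. Then the trajectories through all nearby points of $\hat Z$ cross $t=0$ with $\eta_1\neq0$. Along them the coefficient $\eta_1t^{a-b}/b$ of $dz_1$ in $\xi$ is unbounded, which contradicts Proposition \ref{cone}. So $\eta_1\de_{\eta_1}$ preserves the equations of $C_\infty$, as required.
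\end{proof}

\subsection{The symmetric case}
\begin{proposition}\label{symm}
The metric on $T_1$ is smooth on all of $\cB$. The universal cover of every leaf of $T_1$ is holomorphically isometric to an irreducible compact Hermitian symmetric space of rank at least $2$.
\end{proposition}
\begin{proof}
Take $C=Z_1$. By Lemma \ref{mono} and purity, $B_C$ extends to a finite \'etale cover of $\cB$. A $G^0$-invariant subspace defines a parallel subbundle on this cover, so $G^0$ acts irreducibly.

Suppose that its Lie algebra contains a rank one element $\xi\mapsto\langle\xi,v\rangle\zeta$. A nonzero component of $C_0$ is $G^0$-invariant, so it spans. Hence $\zeta$ is tangent to it at general points, and it is invariant under translation by $\zeta$. The translations that preserve it form a $G^0$-invariant subspace, so the component is the whole space. This contradicts Proposition \ref{cone}. By Lemma \ref{mono}, we conclude that $\beta=1$ along every divisor.

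By Lemma \ref{div}(a), the curvature current of $\det T_1$ then has no mass on $D$. As $\det T_1$ has positive degree on our teardrops, $T_1$ is not flat. The part of $T_1$ fixed by the restricted holonomy group of $B^\circ$ is a parallel subbundle, so it is zero. Thus $T_1^*$ is a sum of nontrivial irreducible de Rham factors, which parallel transport permutes. Let $C$ now be their union. Since $\beta=1$, the cover $B_C$ again extends to a finite \'etale cover, on which each factor is a subbundle. So there is only one factor.

The restricted holonomy group of this factor preserves a fiber of $Z_1$, so it is not transitive on the unit sphere. By the Berger--Simons theorem \cite{Si}, which needs no completeness, the factor is locally symmetric of rank at least $2$. By (A1) it is of compact type, so $\mathrm{Ric}(\omega_1)=\lambda\omega_1$ off $D$ for a constant $\lambda>0$. Neither side has mass on $D$, so $\omega_1$ is smooth by Lemma \ref{reg}. As $\cB$ is compact, the leaves are complete locally symmetric orbifolds, and are covered by the symmetric space.
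\end{proof}

\section{Splitting the universal cover}\label{se6}
\begin{proof}[Proof of Theorem \ref{main}(b)]
We prove the statement for all projective orbifolds with admissible metrics, by induction on the dimension.

Suppose that $K_\cB$ is nef. The positive current $\ddbar\log\det h$ represents $2\pi c_1(\cB)$, so it vanishes. By Lemma \ref{reg}, $\omega$ is smooth and Ricci-flat, hence flat by (A1). The universal cover is then Euclidean.

Otherwise, pass to the finite \'etale cover of Section \ref{se4}. By Propositions \ref{ample} and \ref{symm}, there is a parallel splitting $T\cB=T_1\oplus T_2$ such that every leaf of $T_1$ has a compact universal cover $P$ of one of the two stated types. We use the argument of Reeb and Ehresmann, as H\"oring \cite{Ho} does for manifolds.

Since $P$ is compact and simply connected, the local product structure extends $P\to\cB$ to an \'etale map $P\times\Delta^{n-r}\to\cB$ respecting both foliations. After shrinking the second factor, this is the quotient map onto a saturated open set by the finite fundamental group of the leaf. So $\cB$ is a bundle with fiber $P$ over the stack of leaves, and $T_2$ is a flat connection on it. The bundle becomes trivial over the universal cover of the base. Hence the universal cover of $\cB$ is a product $P\times Q$, and the metric splits by Lemma \ref{ext}.

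The deck group preserves the two foliations. Since $P$ is compact, its image in $\mathrm{Aut}\,Q$ acts properly discontinuously. The quotient is a compact orbifold $\cB_2$ with universal cover $Q$, and it inherits an admissible metric. Its underlying space is the space of leaves, which is normal and maps injectively to a Chow variety of $B$. So $\cB_2$ is projective, and the induction hypothesis applies to it.
\end{proof}

\section{Special K\"ahler metrics and Lagrangian fibrations}\label{se7}
\begin{proof}[Proof of Corollary \ref{split}]
Locally on the parameter space, the family lifts to the universal cover of $\cB$. The tangent bundle of a weighted projective space is ample, by the Euler sequence. So if $b=0$, then $\cV$ is the pullback of the sum of the $TP_i$ over the factors on which the curves have positive degree. This sum is parallel.

Now let $\omega$ be special K\"ahler. There is a holomorphic cubic form $\Xi$ on $B^\circ$ with $R_{i\ov jk\ov l}=g^{p\ov q}\Xi_{ikp}\ov{\Xi_{jlq}}$ \cite{Fr}. If $v,w$ are tangent to different factors, then $R_{v\ov vw\ov w}=0$, so $\Xi(v,w,\cdot)=0$. If a factor $M_j$ occurred, the restriction of $\Xi$ to a general slice $M_j$ would have squared length equal to the scalar curvature, a positive constant. It would extend to a nonzero section of $\mathrm{Sym}^3T^*M_j$. This is impossible, since $M_j$ is rationally connected.
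\end{proof}

We end by checking that Theorem \ref{main} recovers the following known result.

\begin{theorem}[OpenAI \cite{OAI}]
If $f:X\to B$ is a Lagrangian fibration of a projective hyperk\"ahler manifold onto a normal variety, then $B\cong\PP^n$.
\end{theorem}
\begin{proof}
The base is projective of Picard number one, and $f$ is equidimensional \cite{Ma,Ma2}. The metric $\omega_{\rm SK}$ satisfies (A1) by \cite{Fr}, and (A2) by \cite[Proposition 3.1]{LT}, which allows singular $B$. Its potential is a limit of potentials of collapsing Ricci-flat metrics on $X$ (see \cite[\S\S2.2, 3.1]{LT}). These are uniformly bounded \cite{DP,EGZ}, which gives (A3). So Theorem \ref{main} applies.

The set $f^{-1}(B_{\rm sing})$ has codimension at least $2$. Hence $f$ lifts to $X\to\cB$. Since $X$ is simply connected and the fibers are connected, $\pi_1(\cB)=\pi_1(B_{\rm reg})$ is trivial. By Corollary \ref{split} and the Picard number, $\cB=\PP(w_0,\dots,w_n)$.

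We have $R^if_*\cO_X=\Omega^i_\cB$ (see \cite[Lemma 4.1]{Liu}, which rests on \cite{Ou}), and we compare Euler characteristics, in the spirit of \cite{Kim,Liu}. The line bundle $f^*\cO(1)$ is isotropic for the Beauville--Bogomolov form, so its Euler characteristic is $\chi(\cO_X)=n+1$ \cite{Hu}. A general diagonal vector field on $\cB$ has simple zeros at the coordinate points and no others. Its Koszul complex gives
$$n+1=\sum_i(-1)^i\chi(\cB,\Omega_\cB^i(1))=\#\{j:\ w_j=1\}.$$
Thus $\cB=\PP^n$.
\end{proof}

\section{Comments about the hypotheses}\label{se8}
Every weighted projective space is a finite quotient of $\PP^n$ by a group of isometries, so the Fubini--Study metric induces an admissible metric on it. The other factors in Theorem \ref{main} obviously occur.

Without (A2) there is no restriction on $B$: the pullback of the Fubini--Study metric under a finite map $B\to\PP^n$ satisfies (A1) and (A3) off the ramification locus. Without (A3), the cylindrical metric on $(\C^*)^n$ would be allowed on every projective toric variety.

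We have not treated compact K\"ahler spaces that are not projective. The main obstacle is Theorem \ref{exist}, whose proof passes through positive characteristic.

\end{document}
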